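\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\let\l=\lambda
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\om}{\Omega}
\newcommand{\1}{{\bf 1}}
\newcommand{\eps}{\epsilon}
\newcommand{\ul}{u_{\lambda}}
\newcommand{\lc}{\lambda_{\mathrm{crit}}}
\newcommand{\lr}{\lambda_{\mathrm{rad}}}
\newcommand{\sca}{\mathcal{A}}
\newcommand{\scd}{\mathcal{D}}
\newcommand{\scj}{\mathcal{J}}
\newcommand{\scp}{\mathcal{P}}
\newcommand{\sco}{\mathcal{O}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
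\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[The critical cavitation load in 3D nonlinear elasticity]
{The critical cavitation load and the global minimality of radial cavitation in 3D nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical cavitation load for the stored-energy function $W(A)=|A|^q+h(\det A)$ in three dimensions, for every $2\le q<3$ and every convex $h$ obeying the usual hypotheses. It equals the critical load of Ball's radial problem. At every larger load, Ball's radial cavitating solution is a global minimizer of the energy, with no restriction on the symmetry of competing deformations or on the number, position or shape of their cavities. Both facts follow from a calibration, which also gives a sharp lower bound for the energy in terms of the cavity volume. The main step is a Lipschitz truncation theorem, proved by means of a differential inequality for the rotation in the polar decomposition of $\nabla u$. We also identify the principal stretches of all global minimizers when $q>2$ and $h$ is strictly convex, and we disprove a quasiconvexity conjecture of Bevan and Zeppieri.
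\end{abstract}

\maketitle

\section{Introduction}

An elastic solid under sufficient hydrostatic tension can lower its energy by opening a hole. In the variational theory of this effect, which is due to Ball \cite{Ba82}, a deformation $u:\om\to\R^3$ of a bounded Lipschitz domain $\om\subset\R^3$ has energy
\[
I(u)=\int_\om W(\nabla u)\,dx
\]
and is required to agree on $\partial\om$ with the dilation $\ul(x)=\l x$. We consider
\begin{equation}\label{W}
W(A)=\phi(|A|)+h(\det A).
\end{equation}
The model case is $\phi(r)=r^q$ with $2\le q<3$. More generally, we assume the following.
\begin{itemize}
\item[(H0)] $\phi\in C[0,\infty)\cap C^2(0,\infty)$, $\phi(0)=0$, and for some $q\in[2,3)$ we have $0<\phi'(r)\le r\phi''(r)\le(q-1)\phi'(r)$ for all $r>0$.
\item[(H1)] On $(0,\infty)$ the function $h$ is convex and $C^1$, and $h=+\infty$ on $(-\infty,0]$.
\item[(H2)] $h(s)\to+\infty$ as $s\to0+$, and $\liminf_{s\to\infty}h(s)/s>0$.
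\end{itemize}
For a $3\times3$ matrix $F$, let
\[
\sca_F=\{u\in W^{1,1}(\om;\R^3):\ u(x)=Fx\text{ on }\partial\om,\ I(u)<\infty\},\qquad
V(u)=\int_\om(\det F-\det\nabla u)\,dx,
\]
and write $\sca_\l=\sca_{\l\1}$. If $u$ is one-to-one almost everywhere and takes its values in $F\bar\om$, then $V(u)\ge0$ by the area formula, and $V(u)$ is the total volume of the cavities. The critical load $\lc$ is the supremum of those $\l$ for which
\begin{equation}\label{qc}
I(u)\ge I(\ul)\qquad\text{for all }u\in\sca_\l\text{ with }V(u)\ge0.
\end{equation}

When $\om$ is a ball and only radial maps compete, the problem is well understood \cite{Ba82,St85,Si86}. There is a load $\lr$, determined by an ordinary differential equation, below which the minimizer is $\ul$ and above which it has a spherical cavity. Thus $\lc\le\lr$. The basic questions are whether equality holds, and whether the radial cavitating solution still minimizes $I$ when symmetry is not imposed.

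For some materials it does not: James and Spector \cite{JS91} showed that filamentary voids can lower the energy. Sivaloganathan and Spector \cite{SS08} recorded that global minimality was not known for any physically reasonable energy. They proved positive results for classes of incompressible materials with one cavity at the centre, and for shells \cite{SS08b,SS10}. Henao and Serfaty \cite{HS13} studied the interaction of cavities at the critical exponent. Lower bounds on $\lc$ were derived from an isoperimetric estimate by M\"uller, Sivaloganathan and Spector \cite{MSS99}, in the framework of \cite{MS95}. Explicit ones were found by Bevan and Zeppieri \cite{BZ15} and by Bevan and Deane \cite{BD17}. The last of these papers, which is our starting point, calibrates the energy with a fixed null Lagrangian.

Here we answer both questions for every $W$ of the form \eqref{W}. Theorem \ref{main} states that
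\[
\lc=\lr,
\]
and that for every $\l>\lr$ the radial cavitating solution minimizes $I$ in the whole of $\sca_\l$. We also obtain a sharp counterpart of the estimate in \cite{MSS99}. If $F=\diag(a,\l,\l)$ with $0<a\le\l$, then
\begin{equation}\label{sharpintro}
I(u)\ge|\om|\,W(F)+\scp(a,\l)\,V(u)\qquad\text{for all }u\in\sca_F,
\end{equation}
where $\scp(a,\l)$ is the pressure in the cavity of the radial equilibrium that passes through the principal stretches $(a,\l,\l)$. This constant is optimal: see Theorem \ref{sharp}. The energies in \cite{BD17} may also contain an arbitrary convex function of $\cof A$. For these we obtain $\lr$ as a lower bound, and no larger bound holds for the whole class. See Subsection \ref{concrete}.

The proof replaces the single calibration of \cite{BD17} by a family $Q_t\le W$, one for each value $t$ of the hoop stretch of the radial solution. On radial maps this is a field theory in the spirit of \cite{Si86b}. A general map has no spheres to which the values of $t$ could be attached. Instead we lower the mean of its two largest principal stretches in small steps, and we change the calibration after each step. What is needed is a Lipschitz truncation that loses nothing to first order in the size of the step. This is Theorem \ref{trunc}.

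The idea of proving a sharp Jacobian inequality by truncation comes from the proof of the quasiconvexity of the Burkholder function by Agazzi et al.\ \cite{A26}, which was developed in higher dimensions by Huang, Kai and Li \cite{HKL26}. In those papers the truncation is an $L^2$ projection. Its gradient either equals the original one or lies on the boundary of a convex set, and it decreases the Dirichlet integral. We need to control instead the integral of the nonconvex function
\begin{equation}\label{Gt}
G_t(A)=\tfrac12|A|^2-\tfrac12\big(\l_1(A)+\l_2(A)+\l_3(A)-2t\big)_+^2,
\end{equation}
and our construction is different. It rests on a gradient maximum principle.

The properties of \eqref{Gt} are collected in Section \ref{secG}. The truncation and the calibration are constructed in Section \ref{secT}, and the main theorems are proved in Section \ref{secM}. Section \ref{secE} describes the minimizers. It also shows that the function $P$ of \cite{BZ15,BD17}, whose quasiconvexity at $\l\1$ was left open there, is not quasiconvex at that point.

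\subsection{Notation}
We write $A\cdot B=\tr A^TB$, $|A|^2=A\cdot A$ and $x_+=\max\{x,0\}$. The singular values of $A$ are $\l_1\le\l_2\le\l_3$, and
\[
\Lambda(A)=(\l_1,\l_2,\l_3),\qquad\sigma(A)=\l_1+\l_2+\l_3,\qquad\tau(A)=\tfrac12(\l_2+\l_3).
\]
An invertible $A$ has the polar decomposition $A=RU$ with $R=R(A)\in O(3)$. On invertible matrices $\sigma$ and $R$ are smooth, and $D\sigma=R$.

We use the following results of von Neumann, for which see \cite{Le95}. First, $A\cdot B\le\Lambda(A)\cdot\Lambda(B)$, and equality holds only if $A$ and $B$ have a simultaneous ordered singular value decomposition. In particular $|\Lambda(A)-\Lambda(B)|\le|A-B|$. Secondly, a symmetric convex function on $[0,\infty)^3$ that is nondecreasing in each variable becomes a convex function of $A$ when composed with $\Lambda$.

In Sections \ref{secG} and \ref{secT}, integrals are taken over the torus $\R^3/\Z^3$. The maps $Fx+\psi(x)$ with $\psi$ periodic and Lipschitz form the class $\Lip_F$, and $H^1_F$, $H^2_F$ are defined similarly. For matrix fields we put $(\Div S)_i=\partial_kS_{ik}$ and $\nabla S\cdot\nabla A=\partial_lS\cdot\partial_lA$, summing over repeated indices. If $g\in H^2_F$ and $S\in H^1$, then
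\begin{equation}\label{parts}
\int\Div S\cdot\Delta g=\int\nabla S\cdot\nabla(\nabla g).
\end{equation}
We often use the fact that two Sobolev functions have the same derivatives almost everywhere on the set where they agree.

\section{The function $G$ and the rotation $R(\nabla u)$}\label{secG}

The natural objects are $G_1$ and the convex set $\{\tau\le1\}$, but both must be perturbed slightly. Fix $\eps\in(0,1/3)$, put $\theta=1-\eps$, and choose $s>0$ with $3^{-1/s}\ge\theta$. Let
\[
\omega=(\l_1^{-s}+\l_2^{-s}+\l_3^{-s})^{-1/s},\qquad\rho=\sigma-\theta\omega,
\]
with $\omega=0$ when $\l_1=0$. Define
\[
K=\{A:\rho(A)\le2+2\eps\},\qquad c=2+5\eps,\qquad\beta=(\sigma-c)_+,\qquad G(A)=\tfrac12|A|^2-\tfrac12\beta(A)^2.
\]
Finally, let $d(A)=\dist(A,K)$, $d_*(A)=\dist(A,\R^{3\times3}\setminus K)$ and $K'=\{d\le\eps\}$.

\begin{lemma}\label{geom}
\begin{itemize}
\item[(i)] We have $|\omega(A)-\omega(B)|\le|\Lambda(A)-\Lambda(B)|$. The function $\rho$ is a norm, it is smooth on invertible matrices, and $\{\tau\le1\}\subset K\subset\{\tau\le1+\eps\}$.
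\item[(ii)] The open set $\sco=\{\rho<2+4\eps\}$ contains $K'$, and $\sigma-c\le\theta\l_1-\eps$ on $\sco$. In particular $DG(A)=A-\beta R$ is Lipschitz on $\sco$.
\item[(iii)] Let $\Pi$ be the nearest point projection onto $K$, and let $X(A)=A-\Pi A$. Then $\Lambda(A)=\Lambda(\Pi A)+\Lambda(X(A))$. If $A$ is invertible, then $R(A)^TX(A)$ is positive semidefinite.
\end{itemize}
\end{lemma}

\begin{proof}
As a function of $\Lambda$, $\omega$ is concave and homogeneous of degree one. Its partial derivatives $(\omega/\l_i)^{s+1}$ are positive and have sum at most $1$. This gives the Lipschitz bound and the convexity of $\rho$. Smoothness follows from $\omega^{-s}=\tr(A^TA)^{-s/2}$. Since $\theta\l_1\le\omega\le\l_1$, we have $2\tau\le\rho\le2\tau+2\eps\l_1$, which completes (i). Part (ii) follows from $\rho(A)\le\sqrt3|A|$ and $\sigma=\rho+\theta\omega$.

For (iii), note that $\Pi A$ maximizes $B\mapsto X(A)\cdot B$ on $K$, and that $K$ is invariant under left and right multiplication by $O(3)$. Hence $X(A)$ and $\Pi A$ give equality in von Neumann's inequality. Their simultaneous decomposition yields both claims.
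\end{proof}

Recall that $D(d^2)=2X$ is Lipschitz. Since $X(B)\cdot(\Pi A-\Pi B)\le0$, we also have
\begin{equation}\label{d2}
d(A)^2\ge d(B)^2+2X(B)\cdot(A-B)+|X(A)-X(B)|^2.
\end{equation}
The next lemma says that $G$ behaves like a convex function along $\partial K$.

\begin{lemma}\label{tangent}
\begin{itemize}
\item[(a)] For each $B\in K$ there is an affine function $\ell_B$ with $\ell_B(B)=G(B)$ and $\ell_B\le G$ on $\partial K$. The gradients of these functions are uniformly bounded.
\item[(b)] If $B\in K'\setminus\Int K$, then for every $A$
\[
G(A)\ge G(B)+DG(B)\cdot(A-B)+\frac\eps2|A-B|^2-\frac9\eps\Big(|X(A)-X(B)|^2+d_*(A)^2\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $B\in K'$ let $M=(2+2\eps-\rho(B))_+$ and $b=(\sigma(B)+M-c)_+$. Since $\rho(B)+M<c$, we have $b\le\theta\l_1(B)$. Let $R$ be an orthogonal polar factor of $B$, and put
\[
\ell_B(A)=G(B)+(B-bR)\cdot(A-B),\qquad z=\sigma(A)-\sigma(B)-M.
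\]
The function $\frac12x_+^2$ is convex and has a $1$-Lipschitz derivative. Therefore
\[
\tfrac12\beta(A)^2\le\tfrac12b^2+bz+\tfrac12z^2,\qquad\tfrac12\beta(B)^2\ge\tfrac12b^2-bM,
\]
and so
\[
G(A)-\ell_B(A)\ge\tfrac12|A-B|^2-b\big(\sigma(A)-R\cdot A\big)-\tfrac12z^2.
\]
The matrix $\theta B-bR$ has singular values $\theta\l_i(B)-b$. Von Neumann's inequality for this matrix and $A$ reads
\[
b\big(\sigma(A)-R\cdot A\big)\le\theta\big(\Lambda(A)\cdot\Lambda(B)-A\cdot B\big)=\tfrac\theta2\big(|A-B|^2-|\Lambda(A)-\Lambda(B)|^2\big).
\]
It follows that
\begin{equation}\label{ell}
G(A)-\ell_B(A)\ge\tfrac\eps2|A-B|^2+\tfrac\theta2|\Lambda(A)-\Lambda(B)|^2-\tfrac12z^2.
\end{equation}
If $B\in K$ and $A\in\partial K$, then $z=\theta(\omega(A)-\omega(B))$, and (a) follows from Lemma \ref{geom}(i).

In (b) we have $M=0$, so $\ell_B$ is the tangent plane of $G$ at $B$. Let $A'$ and $B'$ be points of $\partial K$ nearest to $A$ and $B$. By Lemma \ref{geom}(iii), the vectors $\Lambda(A)-\Lambda(B)$ and $\Lambda(A')-\Lambda(B')$ differ by at most $e:=|X(A)-X(B)|+d_*(A)$. Also $\sigma(A')-\sigma(B')=\theta(\omega(A')-\omega(B'))$. Hence $|z|\le\theta|\Lambda(A)-\Lambda(B)|+3e$, and so
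\[
z^2\le\theta|\Lambda(A)-\Lambda(B)|^2+9e^2/\eps.
\]
Now (b) follows from \eqref{ell}.
\end{proof}

The following identity is the heart of the argument. It holds because the third derivatives of $g$ cancel in $R\cdot\nabla\Div DG(\nabla g)$.

\begin{lemma}\label{bochner}
Let $g\in H^2_F$ and $A=\nabla g$. On the set $\{A\in\sco\}$ put $Y=\Div DG(A)$ and
\[
\scd=|Y|^2+\beta\big(\nabla R\cdot\nabla A-\beta\,\mathcal K\big),\qquad
\mathcal K=\tfrac12\big(|\Div R|^2+\partial_lR_{ik}\,\partial_kR_{il}\big),
\]
where terms with a factor $\beta$ are zero on $\{\beta=0\}$. Then $\scd\ge0$. If $\varphi\in H^1\cap L^\infty$ vanishes almost everywhere on $\{A\notin K'\}$, then
\begin{gather}
\int Y\cdot\big(\varphi\Delta g+\beta R\nabla\varphi\big)=\int\varphi\,\scd,\label{b1}\\
\Big|\int\varphi\,\big(\nabla[DG(A)]\cdot\nabla A-\scd\big)\Big|\le C_1\int|\nabla\varphi||\nabla A|,\label{b2}
\end{gather}
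where $C_1$ depends only on $\eps$.
\end{lemma}

\begin{proof}
Choose a smooth function $\eta\ge0$, compactly supported in the invertible matrices, that equals $1$ on $\sco\cap\{\l_1>\eps/2\}$. By Lemma \ref{geom}(ii), replacing $\beta$ by $(\eta(\sigma-c))_+$ and $R$ by $\eta R$ does not change $\beta$ or $\beta R$ on $\sco$. All derivatives in the statement are understood after this replacement. The fields $\beta(A)$ and $R(A)$ are then bounded, and they depend continuously in $H^1$ on $g\in H^2_F$.

\smallskip
\noindent\textbf{The sign of $\scd$.} On $\{\beta>0\}$ write $A=RU$ and $\partial_lR=RO_l$, where $O_l$ is antisymmetric. Since $\partial_lU$ is symmetric,
\[
\nabla R\cdot\nabla A=\partial_lR\cdot(\partial_lR\,U)\ge\l_1|\nabla R|^2.
\]
By the Cauchy--Schwarz inequality, $\partial_lR_{ik}\partial_kR_{il}\le|\nabla R|^2$ and
\[
|\Div R|^2=\sum_i\Big(\sum_{k\ne i}(O_k)_{ik}\Big)^2\le2\sum_i\sum_{k\ne i}(O_k)_{ik}^2\le\sum_k|O_k|^2=|\nabla R|^2.
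\]
Thus $\mathcal K\le|\nabla R|^2$. Since $\beta\le\l_1$ on $\sco$, we obtain $\scd\ge0$.

\smallskip
\noindent\textbf{The identity.} Suppose first that $g$ is smooth, and work where $A\in\sco$ and $\beta>0$. There $\partial_l\beta=R\cdot\partial_lA$, so
\[
R\cdot\nabla\Delta g=\Delta\beta-\nabla R\cdot\nabla A.
\]
Applying $\partial_l$ and $\partial_k\partial_l$ to $R_{ik}R_{il}=\delta_{kl}$ gives
\[
R_{ik}\partial_lR_{il}+R_{il}\partial_lR_{ik}=0,\qquad R_{ik}\partial_k\partial_lR_{il}=-\mathcal K.
\]
Hence
\[
R\cdot\nabla\Div(\beta R)=R_{ik}\partial_k\partial_l(\beta R_{il})=\Delta\beta-\beta\mathcal K.
\]
Since $Y=\Delta g-\Div(\beta R)$, it follows that $R\cdot\nabla Y=\beta\mathcal K-\nabla R\cdot\nabla A$. Therefore
\begin{equation}\label{point}
\Div(\beta R^TY)=Y\cdot\Div(\beta R)+\beta R\cdot\nabla Y=Y\cdot\Delta g-\scd.
\end{equation}
The field $\beta R^TY$ is locally Lipschitz on $\{A\in\sco\}$. Both ends of \eqref{point} vanish almost everywhere on $\{\beta=0\}$, so they agree almost everywhere on $\{A\in\sco\}$.

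Take $\xi\in C_c^\infty(\sco)$ with $\xi=1$ on $K'$. Testing \eqref{point} with $\varphi\,\xi(A)$ gives \eqref{b1} with the weight $\varphi\,\xi(A)$, for every $\varphi\in H^1\cap L^\infty$. This identity extends to $g\in H^2_F$ by approximation. For $\varphi$ as in the statement we have $\varphi\,\xi(A)=\varphi$, which proves \eqref{b1}.

Finally, apply \eqref{parts} with $S=\varphi DG(A)$. It shows that $\int\varphi\nabla[DG(A)]\cdot\nabla A$ and $\int\varphi Y\cdot\Delta g$ differ by at most $C\int|\nabla\varphi||\nabla A|$. Since $|Y|\le C|\nabla A|$, inequality \eqref{b2} follows from \eqref{b1}.
\end{proof}

From now on we fix
\[
L=\max\{18/\eps,\ 2C_1^2/\eps^3\}.
\]

\begin{lemma}\label{envelope}
For each integer $j\ge9/\eps$ there is a function $\hat G_j:\R^{3\times3}\to\R$ with Lipschitz gradient such that:
\begin{itemize}
\item[(i)] $\hat G_j(A)-|A|^2/j$ is convex;
\item[(ii)] $\hat G_j\le G+Ld^2$ outside $K$, and $\hat G_j=G+Ld^2$ on $K'\setminus\Int K$;
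\item[(iii)] if $\Gamma:\R^{3\times3}\to\R$ is convex and $\Gamma\le G$ on $\partial K$, then $\liminf_{j\to\infty}\min_K(\hat G_j-\Gamma)\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H_j(A)=G(A)+Ld(A)^2+jd_*(A)^2-|A|^2/j$. By Lemma \ref{tangent}(b) and \eqref{d2}, $H_j$ has an affine minorant touching it at any given point of $K'\setminus\Int K$. Its convex envelope $H_j^{**}$ is therefore finite, and it agrees with $H_j$ on that set. Put $\hat G_j(A)=H_j^{**}(A)+|A|^2/j$. Then (i) and (ii) hold.

The function $\beta^2$ is convex, and the squared distance to any set is $|A|^2$ plus a concave function. Hence $H_j(A+B)+H_j(A-B)\le2H_j(A)+C_j|B|^2$. Translating convex combinations by $\pm B$ shows that $H_j^{**}$ obeys the same inequality. A convex function with this property has a Lipschitz gradient.

For (iii), let $\gamma>0$. By continuity near $\partial K$, and because of the term $jd_*^2$, we have $\Gamma-\gamma<H_j$ on $K$ for large $j$. Consider the function equal to $\max\{H_j^{**},\Gamma-\gamma\}$ on $K$ and to $H_j^{**}$ elsewhere. It equals $H_j^{**}$ near $\partial K$, so it is locally convex and hence convex. It lies below $H_j$, and therefore below $H_j^{**}$. Thus $\hat G_j\ge\Gamma-\gamma$ on $K$.
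\end{proof}

Let $\check G_j$ be the function equal to $G$ on $K$ and to $\hat G_j$ outside $K$. It equals $G+Ld^2$ on $K'$, so it too has a Lipschitz gradient.

\section{Truncation and calibration}\label{secT}

We keep the notation of Section \ref{secG}. Given $g\in H^2_F$, we write
\[
A=\nabla g,\qquad S=D\check G_j(A),\qquad d=d(A),\qquad X=X(A),\qquad\zeta=\min\{1,d/\eps\}.
\]

\begin{lemma}\label{heat}
For every $g\in H^2_F$ and every periodic Lipschitz function $\varphi\ge0$,
\begin{equation}\label{heatineq}
\int\varphi\,\nabla S\cdot\nabla A\ge\int\varphi\Big((1-\zeta^2)\scd+\frac1j\zeta^2|\nabla A|^2\Big)-C_1\int_{\{A\in K'\}}|\nabla\varphi||\nabla A|.
\end{equation}
In particular, $\check G_j$ is quasiconvex.
\end{lemma}

\begin{proof}
Add \eqref{d2} to the same inequality with $A$ and $B$ exchanged, do likewise with Lemma \ref{tangent}(b), and take difference quotients along lines. Together with Lemma \ref{envelope}(i), this gives almost everywhere
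\begin{align*}
\nabla X\cdot\nabla A&\ge|\nabla X|^2\ge|\nabla d|^2,\\
\nabla S\cdot\nabla A&\ge\eps|\nabla A|^2+L|\nabla d|^2\quad\text{on }\{0<d<\eps\},\\
\nabla S\cdot\nabla A&\ge(2/j)|\nabla A|^2\quad\text{on }\{d>0\}.
\end{align*}
Split $\varphi$ as $\varphi\zeta^2+\varphi(1-\zeta^2)$. For the first weight we use the last two inequalities. Where the second weight is nonzero we have $S=DG(A)+2LX$, and we use \eqref{b2} and the first inequality. The derivative of $1-\zeta^2$ produces an error that is confined to $\{0<d<\eps\}$. There it is at most $\varphi$ times
\[
\frac{2C_1}\eps\zeta|\nabla d||\nabla A|\le\frac\eps2\zeta^2|\nabla A|^2+L|\nabla d|^2.
\]
On the same set the two weights together supply at least $\varphi(\eps\zeta^2|\nabla A|^2+L|\nabla d|^2)$, in addition to the term in $\scd$. This proves \eqref{heatineq}.

With $\varphi=1$, inequality \eqref{heatineq} shows that $\int\check G_j(\nabla g)$ does not increase under the heat flow. Since $\nabla g$ converges to $F$ along this flow, $\check G_j$ is quasiconvex.
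\end{proof}

We can now prove the gradient maximum principle.

\begin{proposition}\label{maxp}
Let $F\in K$ and $g\in H^2_F$. If $\Div D\check G_j(\nabla g)=0$ almost everywhere on $\{\nabla g\notin K\}$, then $\nabla g\in K$ almost everywhere.
\end{proposition}

\begin{proof}
For $0<s<\eps/2$ let $\varphi_s=(1-d/s)_+$ and $Z_s=\varphi_s\Delta g+\beta R\nabla\varphi_s$. Almost everywhere we have $Z_s=\Delta g$ on $\{d=0\}$ and $\Div S=0$ on $\{d>0\}$. Hence, by \eqref{parts} and \eqref{b1},
\begin{equation}\label{mp1}
\int\nabla S\cdot\nabla A=\int\Div S\cdot Z_s=\int\varphi_s\scd+2L\int_{\{0<d<s\}}\Div X\cdot Z_s.
\end{equation}
Where $0<d<s$ and $\beta>0$, Lemma \ref{geom}(ii) gives $\l_1(A)\ge\eps$, and so $\l_1(\Pi A)\ge\eps/2$. Thus $X=d\,\nu$, where the unit normal $\nu=D\rho(\Pi A)/|D\rho(\Pi A)|$ is a Lipschitz function of $A$. Consequently $|\Div X-\nu\nabla d|\le Cd|\nabla A|$ almost everywhere on this set. By Lemma \ref{geom}(iii) we have $\nu\nabla d\cdot R\nabla d\ge0$, and therefore
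\[
\Div X\cdot\beta R\nabla\varphi_s=-\frac\beta s\,\Div X\cdot R\nabla d\le C|\nabla A|^2,
\]
with $C$ independent of $s$. The last integral in \eqref{mp1} is thus at most $C\int_{\{0<d<s\}}|\nabla A|^2$, which tends to $0$ with $s$. In the limit,
\[
\int\nabla S\cdot\nabla A\le\int_{\{d=0\}}\scd.
\]
Comparison with \eqref{heatineq} for $\varphi=1$ shows that $\nabla A=0$ almost everywhere on $\{d>0\}$. Hence $\nabla d=0$ almost everywhere, and $d$ is constant. If this constant were positive, then $A$ would be constant, and so equal to $F\in K$. Therefore $d=0$.
\end{proof}

In the next theorem, the truncated gradient need not lie on $\partial K$ where it differs from the original one. However, its energy there may be measured by any convex function that lies below $G$ on $\partial K$, and this will be enough. The proof uses a smoothed free boundary problem of the type studied by Alt and Caffarelli \cite{AC81}.

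\begin{theorem}\label{trunc}
Let $F\in K$ and $u\in\Lip_F$. Let $\Gamma:\R^{3\times3}\to\R$ be convex, with $\Gamma\le G$ on $\partial K$. Then there are a map $g\in\Lip_F$ and a measurable set $D$ such that $\nabla g\in K$ almost everywhere, $\nabla g=\nabla u$ almost everywhere outside $D$, and
\begin{equation}\label{truncineq}
\int_D\max\{G,\Gamma\}(\nabla g)\le\int_D\big(G(\nabla u)+L\,d(\nabla u)^2\big).
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{tangent}(a) we may replace $\Gamma$ by $\max\{\Gamma,\sup_{B\in K}\ell_B\}$, and so assume that $\Gamma\ge G$ on $K$. Choose smooth $\Z^3$-periodic functions $\chi_j:\R^3\to[1/j,1]$ such that $\chi_j(0)=1/j$, and $\chi_j(y)=1$ when $\dist(y,\Z^3)\ge1/j$. Put $\Psi_j=\hat G_j-\check G_j$ and
\[
\scj_j(g)=\int\check G_j(\nabla g)+\chi_j(g-u)\Psi_j(\nabla g),\qquad g\in H^1_F.
\]
The function $\Psi_j$ vanishes outside $K$. It is bounded above independently of $j$, because $\hat G_j\le\max_{\partial K}G$ on $K$ by convexity. Hence
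\begin{equation}\label{upper}
\scj_j(u)\le\int\big(G+Ld^2\big)(\nabla u)+C/j.
\end{equation}

\smallskip
\noindent\textbf{Step 1: a regular critical point.} Fix $j$. The functional $\scj_j$ is continuous on $H^1_F$ and coercive in $\|\nabla g\|_2$. It is unchanged when an element of $\Z^3$ is added to $g$. So it has a minimizer $g^n$ among the maps whose periodic part is a trigonometric polynomial of degree at most $n$, and we may take the mean of that polynomial in $[0,1]^3$. By density, $\limsup_n\scj_j(g^n)\le\scj_j(u)$.

The variation $-\Delta g^n$ is admissible. Write $A=\nabla g^n$ and $\chi=\chi_j(g^n-u)$. Note that $\nabla\chi$ is bounded on $\{A\in K'\}$, independently of $n$. An integration by parts gives
\[
\int(1-\chi)\,\nabla[D\check G_j(A)]\cdot\nabla A+\int\chi\,\nabla[D\hat G_j(A)]\cdot\nabla A\le C\int|\nabla A|,
\]
where $C$ does not depend on $n$. The first integral is at least $-C\int|\nabla A|$, by Lemma \ref{heat}. The second is at least $2j^{-2}\int|\nabla A|^2$, by Lemma \ref{envelope}(i). Hence $(g^n)$ is bounded in $H^2_F$, and a subsequence converges in $H^1$ to some $g_j\in H^2_F$. This map satisfies $\scj_j(g_j)\le\scj_j(u)$ and
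\[
\Div\big(D\check G_j(\nabla g_j)+\chi_j(g_j-u)D\Psi_j(\nabla g_j)\big)=\Psi_j(\nabla g_j)\,D\chi_j(g_j-u).
\]
Both fields under the divergence belong to $H^1$. The second of them and the right-hand side vanish on $\{\nabla g_j\notin K\}$. Proposition \ref{maxp} now shows that $\nabla g_j\in K$ almost everywhere.

\smallskip
\noindent\textbf{Step 2: the limit $j\to\infty$.} Along a subsequence, $g_j\to g$ uniformly and weakly$^*$ in $W^{1,\infty}$, and $\nabla g\in K$. Let $D=\{g-u\notin\Z^3\}$. Then $\nabla g=\nabla u$ almost everywhere outside $D$, and $\chi_j(g_j-u)\to1$ pointwise on $D$. By Lemma \ref{envelope}(iii), and since $\Gamma\ge G$ on $K$,
\[
\scj_j(g_j)\ge\int_D\Gamma(\nabla g_j)+\int_{D^c}G(\nabla g_j)-o(1).
\]
By Lemma \ref{heat}, $G$ agrees on $K$ with a continuous quasiconvex function. Morrey's theorem \cite[Chapter 8]{Dac08} states that integrals of such functions are weakly$^*$ lower semicontinuous in $W^{1,\infty}$. Applied on every cube, it shows that any weak$^*$ limit of $G(\nabla g_j)$ is at least $G(\nabla g)$ almost everywhere. The same holds for $\Gamma$. Together with \eqref{upper}, this gives
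\[
\int_D\Gamma(\nabla g)+\int_{D^c}G(\nabla g)\le\int\big(G+Ld^2\big)(\nabla u).
\]
The integrals over $D^c$ cancel, because $\nabla u=\nabla g\in K$ there. What remains is \eqref{truncineq}.
\end{proof}

\subsection{The calibration}
Let $0<\l<t_0$. Let $m>0$, $w$, $p$ and $E$ be Lipschitz functions on $[\l,t_0]$ such that, almost everywhere,
\begin{equation}\label{structure}
\dot m\ge0,\qquad\dot w\le0,\qquad\dot p\le0,\qquad\dot w+2m+t^2\dot p=0,\qquad\dot E=3(w+t^2p).
\end{equation}
Here a dot denotes $d/dt$. With $G_t$ as in \eqref{Gt}, define
\begin{equation}\label{Q}
Q_t(A)=E(t)+m(t)\big(G_t(A)-t^2\big)+w(t)(\tr A-3t)+p(t)(\det A-t^3).
\end{equation}

\begin{theorem}\label{calib}
Suppose that \eqref{structure} holds, and let
\[
\Phi_{t_0}(A)=\max\{Q_t(A):\ \l\le t\le t_0,\ \tau(A)\le2t\}.
\]
If $\tau(F)\le\l$, $u\in\Lip_F$ and $\tau(\nabla u)\le t_0$ almost everywhere, then $\int\Phi_{t_0}(\nabla u)\ge Q_\l(F)$.
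\end{theorem}

\begin{proof}
In this proof, constants $C$ do not depend on $\eps$ or on the step size $\delta$ introduced below.

\smallskip
\noindent\textbf{Step 1: the choice of $\Gamma$.} Consider the convex functions $\Gamma_t(A)=t^2+(\l_3-t)_+^2$, and put $M=2t-\l_2-\l_3$. Then
\begin{equation}\label{dt}
\tfrac12\partial_t\Gamma_t=\min\{t,\l_2+M\},\qquad\tfrac12\partial_tG_t=\l_1-\min\{\l_1,M\}.
\end{equation}
When $t=\tau(A)$, both $\Gamma_t(A)$ and $G_t(A)$ equal $\frac12(\l_2^2+\l_3^2)$. When $t\ge\tau(A)$, the first quantity in \eqref{dt} is at least $\l_1$. Integration gives
\begin{equation}\label{gap}
\Gamma_t(A)-G_t(A)\ge\tfrac12\min\{\l_1,M\}^2\qquad\text{if }M\ge0.
\end{equation}
On $\partial K$ we have $1\le\tau\le1+\eps$, and on $\{\tau\le2\}$ we have $0\le G-G_1\le C\eps$. So there is an absolute constant $C_0$ such that $\Gamma:=\Gamma_1-C_0\eps\le G$ on $\partial K$. Let $\tilde G=\max\{G,\Gamma\}$. Define $Q^\eps_t$ and $\tilde Q_t$ by \eqref{Q}, with $G_t(A)$ replaced by $t^2G(A/t)$ and $t^2\tilde G(A/t)$ respectively. Then
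\begin{equation}\label{order}
Q_t\le Q^\eps_t\le\tilde Q_t,\qquad\text{and}\qquad Q^\eps_t(A)\le Q_t(A)+C_2\eps\quad\text{if }\tau(A)\le2t,
\end{equation}
with $C_2$ independent of $\eps$.

\smallskip
\noindent\textbf{Step 2: monotonicity in $t$.} We claim that, for each fixed $A$,
\begin{equation}\label{mono}
\partial_t\tilde Q_t(A)\ge-C\sqrt\eps\qquad\text{for a.e. }t\in[\l,t_0]\text{ with }\tau(A)\le(1+3\eps)t.
\end{equation}
Put $b=\frac12\partial_t[t^2\tilde G(A/t)]$. The two equations in \eqref{structure} give
\begin{equation}\label{Qdot}
\partial_t\tilde Q_t(A)=\dot m\,t^2\big(\tilde G(A/t)-1\big)-\dot w\,(b+2t-\tr A)-\dot p\,(t^2b-\det A).
\end{equation}
Now $\tilde G\ge1-C_0\eps$, $\tr A\le\l_1+2\tau(A)$ and $\det A\le\l_1\tau(A)^2$. In view of the signs in \eqref{structure}, it suffices to show that $b\ge\l_1-C\sqrt\eps$.

For almost every $t$, we may compute $b$ from whichever of $G$ and $\Gamma$ attains the maximum at $A/t$. If it is $\Gamma$, then \eqref{dt} gives $b\ge\l_1-C\eps$, because $M\ge-C\eps$ and $\l_1\le\tau(A)$. If it is $G$, then $\Gamma_t(A)-G_t(A)\le C\eps$. By \eqref{gap} this forces $\min\{\l_1,M\}\le C\sqrt\eps$, a bound which is trivial when $M<0$. Hence
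\[
b=\tfrac c2(\sigma(A)-ct)_+\ge\l_1-\min\{\l_1,M\}-C\eps\ge\l_1-C\sqrt\eps.
\]
This proves \eqref{mono}.

\smallskip
\noindent\textbf{Step 3: repeated truncation.} Let $\delta=(t_0-\l)/n\le\eps\l$ and $t_i=t_0-i\delta$. We construct $u_0,\dots,u_n\in\Lip_F$ with $\nabla u_i\in t_iK$, starting from $u_0=u$. Given $u_{i-1}$, we have
\[
\tau(\nabla u_{i-1})\le(1+\eps)t_{i-1}\le(1+3\eps)t_i,\qquad d(\nabla u_{i-1}/t_i)\le C\delta,\qquad F/t_i\in K.
\]
Apply Theorem \ref{trunc} to $u_{i-1}/t_i$, and call the resulting map and set $u_i/t_i$ and $D_i$. The trace and the determinant are null Lagrangians, and $\nabla u_i=\nabla u_{i-1}$ outside $D_i$. Their integrals over $D_i$ are therefore unchanged, and
\begin{equation}\label{step}
\int_{D_i}\tilde Q_{t_i}(\nabla u_i)\le\int_{D_i}Q^\eps_{t_i}(\nabla u_{i-1})+CL\delta^2.
\end{equation}
Define
\[
e_i=\begin{cases}\tilde Q_{t_i}(\nabla u_i)&\text{on }D_1\cup\dots\cup D_i,\\ \Phi_{t_0}(\nabla u)+C_2\eps&\text{elsewhere}.\end{cases}
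\]
On $D_1\cup\dots\cup D_{i-1}$, inequalities \eqref{order} and \eqref{mono} give
\[
Q^\eps_{t_i}(\nabla u_{i-1})\le\tilde Q_{t_i}(\nabla u_{i-1})\le e_{i-1}+C\sqrt\eps\,\delta.
\]
Elsewhere $\nabla u_{i-1}=\nabla u$, and \eqref{order} gives $Q^\eps_{t_i}(\nabla u_{i-1})\le e_{i-1}$. In particular $e_i\le e_{i-1}+C\sqrt\eps\,\delta$ outside $D_i$. Using \eqref{step} on $D_i$, we obtain
\[
\int e_i\le\int e_{i-1}+C\sqrt\eps\,\delta+CL\delta^2.
\]
At the last step, $e_n\ge Q^\eps_\l(\nabla u_n)$ by \eqref{order}. Since $G$ agrees on $K$ with a quasiconvex function, $\int e_n\ge Q^\eps_\l(F)\ge Q_\l(F)$. Summing over $i$ gives
\[
Q_\l(F)\le\int\Phi_{t_0}(\nabla u)+C\sqrt\eps+CL\delta.
\]
The constant $L$ depends only on $\eps$. We let $\delta\to0$ and then $\eps\to0$.
\end{proof}

\section{The value of $\lc$ and the minimality of the radial solution}\label{secM}

Let $W$ be given by \eqref{W}, and put $\mu(r)=\phi'(r)/r$. By (H0), $\mu$ is nondecreasing, $r^{2-q}\mu(r)$ is nonincreasing, and $2\phi(r)\le r^2\mu(r)\le q\phi(r)$. Thus $\phi(r)$ is a convex function of $r^2$, the ratio $\phi(r)/r^2$ is nondecreasing, and $\phi(r)/r^q$ is nonincreasing. If $u\in\sca_F$, then $u\in W^{1,2}$, and both $\phi(|\nabla u|)$ and $\det\nabla u$ are integrable.

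As in \cite{Ba82,St85}, we regard the radial stretch $v$ of a radial equilibrium as a function of its hoop stretch $t$. Put
\begin{equation}\label{mwp}
r=(v^2+2t^2)^{1/2},\qquad m=\mu(r),\qquad w=mv,\qquad p=h'(vt^2),\qquad T=p+w/t^2.
\end{equation}
Then $T$ is the radial Cauchy stress, and the equilibrium equation is
\begin{equation}\label{ode}
\dot T=-2m(t+v)/t^3.
\end{equation}
We also set
\begin{equation}\label{E}
E=W(\diag(v,t,t))+(t-v)\,t^2T.
\end{equation}
Note that $t^2T$ is the derivative of $W(\diag(v,t,t))$ with respect to $v$. Since $h$ is only $C^1$, we give a proof of the facts we need.

\begin{lemma}\label{radial}
Let $0<a\le\l$. Equation \eqref{ode} has a unique locally Lipschitz solution $v>0$ on $[\l,\infty)$ with $v(\l)=a$. It satisfies $v(t)t^2\le a\l^2$, and the functions $m,w,p,E$ satisfy \eqref{structure}. The cavity pressure
\[
\scp(a,\l):=-\lim_{t\to\infty}T(t)
\]
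exists and is continuous in $(a,\l)$. Moreover, for a constant $C$ depending only on $q$,
\begin{equation}\label{tail}
0\le T(t)+\scp(a,\l)\le C\mu(t)/t\qquad(t\ge\l).
\end{equation}
\end{lemma}

\begin{proof}
In terms of $J=vt^2$, the stress $T$ is the sum of the continuous nondecreasing function $h'(J)$ and a $C^1$ function of $(t,J)$ with positive $J$-derivative. For fixed $t$ it maps $(0,\infty)$ onto $\R$. Hence $J$ and $v$ are locally Lipschitz functions of $(t,T)$, and \eqref{ode} has a unique local solution. Along it $p=T-w/t^2$ is locally Lipschitz, and \eqref{ode} is equivalent to $\dot w+2m+t^2\dot p=0$.

Let $\kappa=\mu'(r)/(r\mu(r))$. By (H0) we have $0\le\kappa\le r^{-2}\le t^{-2}$. Put
\[
\alpha_1=\frac{2v}t,\qquad\alpha_2=\frac{2(1+\kappa vt)}{1+\kappa v^2}.
\]
Almost everywhere,
\[
\dot m=\kappa m(v\dot v+2t),\qquad-t^2\dot p=\dot w+2m=m(1+\kappa v^2)(\dot v+\alpha_2),\qquad\dot J=t^2(\dot v+\alpha_1).
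\]
Convexity of $h$ gives $\dot p\dot J\ge0$, so $-\dot v$ lies between $\alpha_1$ and $\alpha_2$. Thus $v$ decreases, and $v\le t$. It follows that $\alpha_1\le2\le\alpha_2\le2t/v$, and hence
\[
2v/t\le-\dot v\le\alpha_2\le2t/v.
\]
This gives $\dot J\le0$, $\dot p\le0$ and $\dot m\ge0$. It also gives
\[
\dot w/m=(1+\kappa v^2)\dot v+2\kappa vt\le-2v/t+2\kappa vt\le0.
\]
The equation for $\dot E$ follows by differentiating \eqref{E} and using $\frac d{dt}(t^2T)=2tp-2m$.

Finally, $0\le-\dot T\le4\mu(\sqrt3\,t)/t^2$. So the solution exists for all $t\ge\l$, and \eqref{tail} holds because $t^{2-q}\mu(t)$ is nonincreasing and $q<3$. The bound in \eqref{tail} tends to $0$ as $t\to\infty$, uniformly in $(a,\l)$. Continuous dependence on the initial data then gives the continuity of $\scp$.
\end{proof}

Suppose that $a<\l$, and let $B_1$ be the unit ball. Define $t(s)$ by $s\,t'(s)=v(t)-t$ and $t(1)=\l$, and set
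\[
u_{a,\l}(x)=t(|x|)\,x.
\]
Since $\l-a\le t-v\le t$, the function $t(s)$ exists on $(0,1]$ and tends to $\infty$ as $s\to0$. The map $u_{a,\l}$ is one-to-one, it agrees with $\ul$ on $\partial B_1$, and its principal stretches are $(v,t,t)$. The function $\frac d{dt}\log(st)=-v/(t(t-v))$ is integrable on $[\l,\infty)$. Hence $s\,t(s)$ decreases to a cavity radius $r_0>0$ as $s\to0$. By \eqref{structure} and \eqref{E},
\[
\frac d{ds}\big(s^3E(t(s))\big)=3s^2W(\diag(v,t,t)),\qquad\lim_{t\to\infty}\frac{E(t)}{t^3}=-\scp(a,\l).
\]
Therefore $u_{a,\l}\in\sca_\l$ when $\om=B_1$, and
\begin{equation}\label{radenergy}
I(u_{a,\l})=|B_1|\big(E(\l)+\scp(a,\l)\,r_0^3\big),\qquad V(u_{a,\l})=|B_1|\,r_0^3.
\end{equation}

We will use the covering argument of Ball and Murat \cite{BM84}. By Vitali's theorem, any bounded open set can be filled, up to a null set, with disjoint scaled translates of a given Lipschitz domain. A map with affine boundary values can thus be transplanted to that set without changing the normalized distribution of its gradient.

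\begin{proposition}\label{lower}
Let $0<a\le\l$. Define $Q_t$ by \eqref{Q}, using the solution in Lemma \ref{radial}, and let $\Phi=\sup_{t\ge\l}Q_t$. Then $\Phi\le W$. If $\tau(F)\le\l$ and $u\in\sca_F$, then
\begin{equation}\label{lowerineq}
I(u)\ge\int_\om\Phi(\nabla u)\,dx\ge|\om|\,Q_\l(F)+\scp(a,\l)V(u).
\end{equation}
\end{proposition}

\begin{proof}
Write $b=(\sigma(A)-2t)_+$. Substituting \eqref{E} into \eqref{Q} gives
\begin{equation}\label{WQ}
\begin{split}
W(A)-Q_t(A)={}&\Big[\phi(|A|)-\phi(r)-\tfrac m2(|A|^2-r^2)\Big]+\Big[h(\det A)-h(vt^2)-p(\det A-vt^2)\Big]\\
&+\tfrac m2(b-v)^2+w(b+2t-\tr A).
\end{split}
\end{equation}
The first two terms are nonnegative by convexity, and the last because $\tr A\le\sigma(A)$. Hence $Q_\l\le\Phi\le W$, and $\Phi(\nabla u)$ is integrable.

Write $\scp=\scp(a,\l)$ and $\bar Q_t=Q_t+\scp\det$. This is \eqref{Q} with $p+\scp$ and $E+\scp t^3$ in place of $p$ and $E$, and \eqref{structure} still holds. By \eqref{tail},
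\[
|p+\scp|\le C\mu(t)/t,\qquad0\le\frac d{dt}(E+\scp t^3)\le C\phi'(t).
\]
Consequently
\begin{equation}\label{growth}
|\bar Q_t(A)|\le C\phi(t)\qquad\text{if }t\ge\l\text{ and }\tau(A)\le2t.
\end{equation}

By transplanting $u$ we may assume that $\om$ is the unit cube, and we extend $u-Fx$ periodically. We now use the classical Lipschitz approximation by maximal functions; see \cite{AF84} or \cite[Section 6.6.3]{EG92}. For all large $k$ it provides $u_k\in\Lip_F$ such that $|\nabla u_k|\le Ck$ and such that the set $N_k=\{\nabla u_k\ne\nabla u\}$ satisfies
\[
|N_k|\le\frac Ck\int_{\{|\nabla u|>k\}}|\nabla u|\le\frac C{\phi(k)}\int_{\{|\nabla u|>k\}}\phi(|\nabla u|).
\]
Apply Theorem \ref{calib} to $u_k$ and $\bar Q_t$, with $t_0=Ck$. By \eqref{growth},
\[
\bar Q_\l(F)\le\int_{\om\setminus N_k}\big(\Phi(\nabla u)+\scp\det\nabla u\big)\,dx+C\phi(k)|N_k|.
\]
The last term tends to $0$ as $k\to\infty$, and \eqref{lowerineq} follows.
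\end{proof}

Since $G_\l(\diag(a',\l,\l))=\l^2$ for $0\le a'\le\l$, we have
\begin{equation}\label{values}
Q_\l(\l\1)=E(\l),\qquad Q_\l(\diag(a,\l,\l))=W(\diag(a,\l,\l)).
\end{equation}
The function $a'\mapsto W(\diag(a',\l,\l))$ is strictly convex, so \eqref{E} also gives
\begin{equation}\label{strict}
E(\l)<W(\l\1)\qquad\text{if }a<\l.
\end{equation}

\begin{theorem}\label{sharp}
Let $W$ satisfy \eqref{W} and {\rm(H0)--(H2)}, and let $F=\diag(a,\l,\l)$ with $0<a\le\l$. Then \eqref{sharpintro} holds for every $u\in\sca_F$, and
\[
\scp(a,\l)=\inf\Big\{\frac{I(u)-|\om|W(F)}{V(u)}:\ u\in\sca_F,\ V(u)>0\Big\}.
\]
\end{theorem}

\begin{proof}
Inequality \eqref{sharpintro} follows from \eqref{lowerineq} and \eqref{values}. It remains to bound the infimum from above.

If $a=\l$, transplant $u_{a',\l}$ to $\om$, where $a'<\l$. By \eqref{radenergy} and \eqref{strict}, its quotient is less than $\scp(a',\l)$. This tends to $\scp(\l,\l)$ as $a'\to\l$.

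If $a<\l$, take a small $\gamma>0$ and define $a'\in(0,a)$ by $\gamma\l+(1-\gamma)a'=a$. Let $f\ge0$ be a periodic sawtooth function with slopes $\l-a$ and $a'-a$, taken in the proportions $\gamma$ and $1-\gamma$. The maps
\[
x\mapsto Fx+\min\big\{f(kx_1)/k,\ \tfrac a2\dist(x,\partial\om)\big\}\,(1,0,0)
\]
have uniformly bounded gradients, and their Jacobians are bounded away from $0$. Their gradients equal $\l\1$ and $\diag(a',\l,\l)$ on open sets whose volume fractions tend to $\gamma$ and $1-\gamma$ as $k\to\infty$. Transplant $u_{a,\l}$ into each component of the first set. By \eqref{radenergy} and \eqref{E}, the resulting maps satisfy $V\to\gamma r_0^3|\om|$ and
\[
\frac I{|\om|}\to\gamma\big(E(\l)+\scp(a,\l)r_0^3\big)+(1-\gamma)W(\diag(a',\l,\l))=W(F)+\gamma\scp(a,\l)r_0^3+o(\gamma).
\]
Now let $\gamma\to0$.
\end{proof}

\begin{remark}
The map $Fx$ therefore minimizes $I$ among deformations with $V(u)\ge0$ if and only if $\scp(a,\l)\ge0$. This locates the onset of cavitation whenever the two largest boundary stretches are equal. The limit of such quotients for small cavity volume is the volume derivative that Negr\'on-Marrero and Sivaloganathan \cite{NS12} proposed as a criterion for cavitation.
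\end{remark}

We come to the main result of the paper.

\begin{theorem}\label{main}
Let $W$ satisfy \eqref{W} and {\rm(H0)--(H2)}. The equation $\scp(\l,\l)=0$ has exactly one solution $\lr$, and $\lc=\lr$. More precisely, let $v_*$ be the solution of \eqref{ode} with $v_*(\lr)=\lr$, and let $E_*$ be the corresponding function \eqref{E}.
\begin{itemize}
\item[(a)] Let $\l\le\lr$ and $u\in\sca_\l$, and suppose that $V(u)\ge0$ or $h'(\l^3)\ge0$. Then $I(u)\ge I(\ul)$. The inequality is strict if $\l<\lr$ and $u\ne\ul$.
\item[(b)] Let $\l>\lr$. Then
\[
\min_{u\in\sca_\l}I(u)=|\om|\,E_*(\l)<I(\ul).
\]
When $\om=B_1$, the minimum is attained by $u_{v_*(\l),\l}$, which is Ball's radial solution with a stress-free cavity.
\end{itemize}
\end{theorem}

\begin{proof}
Consider the solution of \eqref{ode} with $a=\l$. The function $p$ is nonincreasing and tends to $-\scp(\l,\l)$. Together with \eqref{tail}, this gives
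\[
-h'(\l^3)\le\scp(\l,\l)\le C\mu(\l)/\l-h'(\l^3).
\]
By (H2), $\scp(\l,\l)$ is positive for small $\l$ and negative for large $\l$. Let $\lr$ be any zero of this continuous function.

Let $\l>\lr$ and $a=v_*(\l)<\l$. The solution starting from $(a,\l)$ is the restriction of $v_*$, so $\scp(a,\l)=0$. Proposition \ref{lower} with $F=\l\1$ gives $I(u)\ge|\om|E_*(\l)$ for all $u\in\sca_\l$. By \eqref{radenergy}, equality holds for $u_{a,\l}$ on $B_1$, and for its transplant on $\om$. With \eqref{strict}, this proves (b).

These minimizers have $V>0$ and less energy than $\ul$. Theorem \ref{sharp} therefore shows that $\scp(\l,\l)<0$ for all $\l>\lr$. Hence the zero is unique, and $\scp(\l,\l)>0$ for $\l<\lr$.

If $V(u)>0$, part (a) now follows from Theorem \ref{sharp}. In the remaining cases $h'(\l^3)V(u)\le0$, and convexity of $h$ gives
\[
I(u)-I(\ul)\ge\int_\om\big(\phi(|\nabla u|)-\phi(|\l\1|)\big)\,dx.
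\]
Since $A\mapsto\phi(|A|)$ is strictly convex, the right-hand side is positive unless $u=\ul$.
\end{proof}

\begin{remark}
No invertibility condition has been used in (b). The radial solution is therefore also a minimizer in every smaller class that contains it, such as the class defined by condition (INV) of \cite{MS95}. The proviso in (a) matters only under compression, where interpenetration of matter can lower the energy \cite{JS92}.
\end{remark}

\subsection{An explicit bound, and energies with a cofactor term}\label{concrete}
The equation $\scp(\l,\l)=0$ involves $h$ on the whole interval $(0,\l^3]$. For comparison with \cite{BD17}, we extract a condition that involves only $h'(\l^3)$.

\begin{corollary}\label{explicit}
Let $W(A)=|A|^q+Z(\cof A)+h(\det A)$, where $2\le q<3$, $Z:\R^{3\times3}\to[0,\infty)$ is convex, and $h$ satisfies {\rm(H1)} and {\rm(H2)}. Let $\lr$ be the load given by Theorem \ref{main} for $Z=0$. Then the conclusion of Theorem \ref{main}(a) holds for $W$. In particular, $\ul$ minimizes $I$ in $\sca_\l$ whenever
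\begin{equation}\label{explicitineq}
0\le\l^{3-q}h'(\l^3)\le4q\,3^{(q-4)/2}.
\end{equation}
\end{corollary}

\begin{proof}
The cofactor is a null Lagrangian in $W^{1,2}$. By Jensen's inequality, the term involving $Z$ is therefore minimized by $\ul$, and the first claim follows.

For the second, take the solution of \eqref{ode} with $a=\l$, and put $m_0=m(\l)=q(\sqrt3\l)^{q-2}$ and $t_1=3\l/2$. We have $2m+\dot w\ge0$, $m\ge m_0$, $\dot w\le0$ and $\int_\l^\infty|\dot w|\,dt\le m_0\l$. Hence
\[
\scp(\l,\l)+h'(\l^3)=\int_\l^\infty\frac{2m+\dot w}{t^2}\,dt\ge\int_\l^\infty\frac{2m+\dot w}{\max\{t,t_1\}^2}\,dt
\ge2m_0\Big(\frac{t_1-\l}{t_1^2}+\frac1{t_1}\Big)-\frac{m_0\l}{t_1^2}=\frac{4m_0}{3\l}.
\]
Thus \eqref{explicitineq} implies $\scp(\l,\l)\ge0$, that is, $\l\le\lr$.
\end{proof}

The corresponding upper bound in \cite{BD17}, which rests on two numerically supported conjectures, is at most $q2^{-(q+3)/2}\nu_1^{2-q}$ with $\nu_1\approx0.4501$. The bound in \eqref{explicitineq} is more than seven times as large for every $q\in(2,3)$.

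\section{The form of the minimizers, and the function $P$}\label{secE}

Above the critical load, minimizers are never unique, since the radial solution can be transplanted using any filling of $\om$ by balls. The calibration shows that their gradients nevertheless all take values in the same set as that of the radial solution.

\begin{proposition}\label{form}
Let $W(A)=|A|^q+h(\det A)$, where $2<q<3$ and $h$ satisfies {\rm(H1)} and {\rm(H2)} and is strictly convex on $(0,\infty)$. Let $\l\ge\lr$, and let $u$ minimize $I$ in $\sca_\l$. Then for almost every $x$ the matrix $\nabla u(x)$ is symmetric, with eigenvalues $(v_*(t),t,t)$ for some $t=t(x)\ge\l$. In particular, the extension of $u$ by $\ul$ is the gradient of a convex function on $\R^3$.
\end{proposition}

\begin{proof}
Equality holds in \eqref{lowerineq} with $a=v_*(\l)$ and $F=\l\1$. So $W(A)=\Phi(A)$ for $A=\nabla u(x)$ and almost every $x$. Since $q>2$, the first term on the right of \eqref{WQ} tends to $\infty$ with $t$. Hence $W(A)=Q_t(A)$ for some finite $t\ge\l$, and all four terms in \eqref{WQ} vanish. With $v=v_*(t)$, this means that
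\[
|A|^2=v^2+2t^2,\qquad\det A=vt^2,\qquad\tr A=\sigma(A)=v+2t.
\]
These equations determine the elementary symmetric functions of $\Lambda(A)$, so $\Lambda(A)=(v,t,t)$. The equality $\tr A=\sigma(A)$ forces $R(A)=\1$.
\end{proof}

The arguments of \cite{BZ15,BD17} lead to the function
\[
P(A)=\l_1\l_2+\l_1\l_3+\l_2\l_3-\l(\l_1+\l_2+\l_3),
\]
which vanishes at $\l\1$. Bevan and Zeppieri conjectured that $P$ is quasiconvex at $\l\1$. Bevan and Deane showed that $P$ agrees to second order at $\l\1$ with the null Lagrangian $N(A)=\tr\cof A-\l\tr A$. The term of third order decides the question.

\begin{proposition}\label{P}
For every $\l>0$ there is $\psi\in C_c^\infty(\om;\R^3)$, arbitrarily small in $C^1$, such that $\int_\om P(\l\1+\nabla\psi)\,dx<0$.
\end{proposition}

\begin{proof}
By scaling we may take $\l=1$. If $A=RU$ with $R\in SO(3)$, then
\[
P(A)-N(A)=(\1-R)\cdot(\cof U-U)=\tfrac12(R-\1)^T(R-\1)\cdot(\cof U-U).
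\]
Let $A=\1+s\nabla\psi$, let $e$ be the symmetric part of $\nabla\psi$, and let $\xi=\frac12\curl\psi$. Then
\[
(R-\1)^T(R-\1)=s^2\big(|\xi|^2\1-\xi\otimes\xi\big)+O(s^3),\qquad\cof U-U=s\big((\tr e)\1-2e\big)+O(s^2).
\]
Since $\int_\om N(A)\,dx=0$, it follows that
\[
\int_\om P(\1+s\nabla\psi)\,dx=s^3\int_\om\xi\cdot e\,\xi\,dx+O(s^4).
\]
Choose $\psi_0\in C_c^\infty(\om;\R^3)$ with $\curl\psi_0\not\equiv0$. Choose $f\in C_c^\infty(\om)$ equal to $|x|^2/2$ near the support of $\psi_0$. For $\psi=\psi_0-k\nabla f$, the coefficient of $s^3$ is a constant minus $\frac k4\int_\om|\curl\psi_0|^2\,dx$. This is negative for large $k$, and $s\psi$ then has the required property for small $s>0$.
\end{proof}

\end{document}
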